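\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\nor}[1]{\left\|#1\right\|}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\ind{\mathbf{1}}

\begin{document}
\title{\textsc{Brownian limit of self-avoiding walks above four dimensions, without a small parameter}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $I_n$ be the self-intersection local time of a symmetric random walk with finite variance on $\Z^d$, $d\geq5$. We study the polymer measure with density proportional to $e^{-\beta I_n}$, where $\beta\in]0,\infty]$ and $\beta=\infty$ is the self-avoiding walk. The known proofs of its convergence to Brownian motion need a small parameter. We show that the bubble condition alone implies this convergence, and that this condition is stable under perturbations of the step law and of $\beta$. It holds for every $\beta$ when the steps have a power-law tail of index $\alpha<d/2$. Hence, at any strength of repulsion, the polymer converges to Brownian motion for an open and dense set of step laws. The lace expansion is not used.
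\end{abstract}

\section{Introduction}
Let $X_t=\xi_1+\dots+\xi_t$ be a random walk on $\Z^d$ whose increments have law $\mu$. We use two sets of hypotheses.

\paragraph{Assumption 1:}
\begin{itemize}
\item $\mu$ is symmetric and its support generates $\Z^d$.
\item $\sum_x|x|^2\mu(x)<\infty$.
\end{itemize}

\paragraph{Assumption 2:}
\begin{itemize}
\item $\mu$ is symmetric.
\item There are $\alpha,k_1,k_2>0$ such that $k_1|x|^{-d-\alpha}\leq\mu(x)\leq k_2|x|^{-d-\alpha}$ for $x\neq0$.
\end{itemize}
Here $|\cdot|$ is the supremum norm. The self-intersection local time (SILT) is
\[
I_n=\sum_{x\in\Z^d}l_n(x)^2\quad\text{with}\quad l_n(x)=\sum_{t=0}^n\ind_{X_t=x}.
\]
For $\beta\in]0,\infty]$ put $\lambda=1-e^{-2\beta}$, and give to the path $\omega=(\xi_1,\dots,\xi_n)$, of length $|\omega|=n$, the weight
\[
w(\omega)=\prod_{t=1}^n\mu(\xi_t)\prod_{0\leq s<t\leq n}\left(1-\lambda\ind_{X_s=X_t}\right).
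\]
Let $c_n$ be the total weight of these paths and $c_n(x)$ the weight of those ending at $x$. The polymer measure is $\PP_n=w/c_n$. For $\beta<\infty$ its density with respect to the random walk is proportional to $e^{-\beta I_n}$. For $\beta=\infty$ it is the self-avoiding walk.

This measure is one of the main reasons for studying the SILT. It is put forward by Laurent \cite{Laurent}, who extends the work of Castell \cite{Castell} and computes the upper large deviations of $\sum_xl_n(x)^q$, in continuous time, under assumption 2 with $\alpha\leq2$ and $q(d-\alpha)\geq d$. Upper deviations describe attraction. We treat here repulsion of arbitrary strength.

A simple count suggests what to expect. With finite variance, the two halves of a walk of length $n$ have about $n^{2-d/2}$ intersections at macroscopic distance from their junction. This gives three cases:
\begin{itemize}
\item $d<4$ (subcritical case): the repulsion is felt at every scale and should change the exponents.
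\item $d=4$ (critical case): logarithmic corrections are expected.
\item $d>4$ (supercritical case): the repulsion should act only locally, and the polymer should converge to Brownian motion, whatever $\mu$ and $\beta$.
\end{itemize}
The difficulty is that the count concerns the free walk, whereas it is needed for the polymer. To formulate it for the polymer, set
\[
z_c=\lim_n c_n^{-1/n},\qquad G_z(x)=\sum_{n\geq0}c_n(x)z^n,\qquad B(z)=\sum_xG_z(x)^2 .
\]
The limit exists by submultiplicativity, and $c_nz_c^n\geq1$. The \emph{bubble condition} is $B(z_c)<\infty$.

Here is what is known in dimension $d\geq5$.
\begin{itemize}
\item Brydges and Spencer \cite{BS} introduced the lace expansion and proved diffusive behaviour for small $\beta$.
\item Hara and Slade \cite{HS1,HS2} proved the bubble condition and the Brownian limit for the nearest-neighbour walk with $\beta=\infty$. Their proof is computer assisted and uses that the bubble is numerically small.
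\item Sufficiently spread-out laws are treated in \cite{MS}, and sufficiently spread-out long-range laws by Heydenreich \cite{Hey} and Chen and Sakai \cite{CS}.
\item Duminil-Copin and Panis \cite{DP}, and Duminil-Copin, Markar, Panis and Slade \cite{DMPS}, obtain mean-field bounds without the lace expansion, in weakly interacting or spread-out regimes.
\item Without any smallness, the bubble condition gives $\sum_nc_nz^n\asymp(z_c-z)^{-1}$ (see \cite{BFF} and \cite[Section 1.5]{MS}) and $c_n\asymp z_c^{-n}$ (see Hutchcroft \cite{Hut1}). To our knowledge it was not known to imply diffusive behaviour.
\end{itemize}

\paragraph{Main results}$ $

The first statement supplies examples. Its hypothesis $d>2\alpha$ is the supercritical condition of \cite{Laurent} for $q=2$, but $\alpha$ may now exceed $2$.

\begin{prop}\label{long}
Under assumption 2 with $d>2\alpha$, the bubble condition holds for every $\beta\in]0,\infty]$.
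\end{prop}

\begin{theo}{\bf Brownian limit.}\label{brown}
Let $d\geq5$ and $\beta\in]0,\infty]$. Suppose that assumption 1 and the bubble condition hold. Then there are $A\in[1,\infty[$ and a positive definite matrix $\Sigma$ such that, as $n\to\infty$:
\begin{enumerate}
\item $c_nz_c^n\to A$;
\item $\frac1n\EE_n[X_nX_n^{\top}]\to\Sigma$ and $\max_x\PP_n(X_n=x)=n^{-d/2+o(1)}$;
\item under $\PP_n$, the process $(X_{\lfloor nt\rfloor}/\sqrt n,\ 0\leq t\leq1)$ converges in law, in the Skorokhod space, to the Brownian motion with covariance $\Sigma$.
\end{enumerate}
\end{theo}

Conversely, the first two conclusions imply the bubble condition.

\begin{theo}{\bf Stability.}\label{stab}
Let $(\mu,\beta)$ satisfy the hypotheses of theorem \ref{brown}. Then the bubble condition holds for every $(\mu',\beta')$ with $\mu'$ symmetric and $\nor{\mu'-\mu}_1+|e^{-\beta'}-e^{-\beta}|$ small enough.
\end{theo}

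Let $\mathcal M_p$ be the set of symmetric laws with a moment of order $p$, with the distance $\sum_x(1+|x|^p)|\mu(x)-\mu'(x)|$.

\begin{theo}{\bf Generic Brownian behaviour.}\label{generic}
Let $d\geq5$. The conclusions of theorem \ref{brown} hold in each of the following cases.
\begin{enumerate}
\item $\mu$ satisfies assumption 2 with $2<\alpha<d/2$, and $\beta\in]0,\infty]$ is arbitrary.
\item $\beta\in[\beta_0,\infty]$ and $\mu$ belongs to an open dense subset of $\mathcal M_p$ depending on $\beta_0$. Here $\beta_0>0$ and $p\in[2,d/2[$ are arbitrary.
\item $\mu\in\mathcal M_2$ is close enough in total variation to the nearest-neighbour law, and $\beta$ is large enough.
\end{enumerate}
\end{theo}

Since the set in the second point is open, its finitely supported elements are dense as well. We do not prove that the exceptional laws are absent. For instance, the nearest-neighbour walk on $\Z^5$ with intermediate $\beta$ is not covered. For such a model, theorem \ref{brown} reduces the whole question to the bubble condition.

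\paragraph{Sketch of the proof}$ $

A finite bubble may be large, but its tail is small. So the interaction across a given time is almost of finite range (lemma \ref{local}). This replaces the small parameter.

What remains is a strong interaction at short range, which could carry memory for ever. To exclude this we construct a two-sided infinite polymer, as Lawler \cite{Lawler} did in the perturbative case. Any past can be joined to any future by a path whose length and displacement have prescribed residues. This surgery, in the spirit of Kesten's pattern theorem \cite{Kesten}, shows that the polymer forgets its past, and also its position modulo $3$ (proposition \ref{mix}). The ergodic argument is a version of one of Berbee \cite{Berbee}.

The central step turns this qualitative information into a power law (proposition \ref{upper}). A long polymer is almost a sum of conditionally independent pieces. As in the method of Hal\'asz \cite{Halasz}, we study the level sets of their characteristic functions. Equidistribution modulo $3$ makes the map $k\mapsto3k$ injective on these sets, which produces the exponent $d/2$. The errors made at each scale are absorbed by submultiplicativity. The hypotheses of proposition \ref{upper} survive perturbation and its conclusion improves them, which gives theorem \ref{stab}. It also gives a polynomial mixing rate, and theorem \ref{brown} follows by the doubling argument of Ibragimov \cite{Ibra}.

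Proposition \ref{long} is independent of the rest. If the polymers with steps at most $s$ were too heavy, joining them by jumps of size $s$ would make the model supercritical. Cut-offs on the range are also the basis of Hutchcroft's non-perturbative analysis of long-range percolation \cite{Hut2}.

Section 2 contains two lemmas on the bubble diagram. Section 3 establishes the loss of memory and section 4 the upper bound. Theorem \ref{brown} is proved in section 5, and the remaining statements in section 6.

\section{Around the bubble diagram}
In this section $\mu\neq\delta_0$ is any symmetric law, and we fix $z\leq z_c$ and $b$ such that $B(z)\leq b$. Put
\[
W(\omega)=z^{|\omega|}w(\omega),\qquad a_n(x)=z^nc_n(x),\qquad a_n=\sum_xa_n(x).
\]
Norms and convolutions of $a_n$ refer to the function $a_n(\cdot)$. The weight $W$ is invariant under reversing the order of the steps, and under changing all their signs. For the concatenation of two paths, with time measured from the junction,
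\begin{equation}\label{concat}
W(\omega\omega')=W(\omega)\phi(\omega,\omega')W(\omega'),\qquad
\phi(\omega,\omega')=\prod_{s<0<t}\left(1-\lambda\ind_{X_s=X_t}\right)\leq1 .
\end{equation}
In particular $a_{n+m}(\cdot)\leq a_n*a_m$. The first lemma is known \cite{BFF,MS,Hut1}. We need its uniformity.

\begin{lemma}\label{bounded}
For all $n$, $a_n\leq C_0:=100b^2$.
\end{lemma}

\begin{proof}
Let $\chi(y)=\sum_nc_ny^n$ for $y<z$. Take two paths from $0$. Cut the first at its last visit to the trace of the second, and cut the second at its last visit to this point. The initial pieces have the same endpoint. The final pieces, one of them reversed, form a path with a marked time at which $\phi=1$. Hence $\chi(y)^2\leq b\sum_n(n+1)c_ny^n=b\,(y\chi(y))'$.

Integrating the resulting bound on the derivative of $1/(y\chi)$ between $y$ and $z$ gives $\chi(y)\leq b/(1-y/z)$. With $y=zn/(n+1)$ we get $\sum_{m\leq n}a_m\leq eb(n+1)$. So there is $m\leq n$ such that $a_m$ and $a_{n-m}$ are both at most $3eb$, and $a_n\leq a_ma_{n-m}$.
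\end{proof}

Let $\phi_r$ be the product in (\ref{concat}) restricted to $-r\leq s<0<t\leq r$, and set
\begin{equation}\label{tau}
\tau(r)=\sum_{\max(s,t)>r}\ \sum_xa_s(x)a_t(x)=B(z)-\Big\|\sum_{s\leq r}a_s\Big\|_2^2 .
\end{equation}
Note that $\tau(r)\to0$ as $r\to\infty$.

\begin{lemma}\label{local}
For paths $\omega_1,\dots,\omega_k$ of given lengths, all at least $r$, put
\[
\widetilde W(\omega_1,\dots,\omega_k)=\prod_{i=1}^kW(\omega_i)\prod_{i=1}^{k-1}\phi_r(\omega_i,\omega_{i+1}).
\]
Then $\widetilde W\geq W(\omega_1\cdots\omega_k)$, and the difference has total mass at most $kC_0^k\tau(r)$.
\end{lemma}

\begin{proof}
The difference $\phi_r-\phi$ is nonnegative and at most the number of pairs $s,t\geq1$ with $\max(s,t)>r$ and $X_{-s}=X_t$. Among the paths of a given length, those with $X_t=x$ have weight at most $C_0a_t(x)$. So, for any two lengths,
\begin{equation}\label{two}
\sum_{\omega,\omega'}W(\omega)W(\omega')(\phi_r-\phi)(\omega,\omega')\leq C_0^2\tau(r).
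\end{equation}
If $e_k$ is the error for $k$ pieces, splitting off the last piece gives $e_k\leq C_0^2\tau(r)+C_0e_{k-1}$.
\end{proof}

In what follows $\theta$ denotes a character of $\Z^d$ which is trivial on $3\Z^d$. For $n\geq2r$ and two words $u,v$ of $r$ steps, let
\[
W_n^\theta(u,v)=\sum\theta(X_n)W(\omega),
\]
where the sum runs over the paths of length $n$ which begin with $u$ and end with $v$.

\section{Loss of memory}
In this section $z=z_c$ and the hypotheses of theorem \ref{brown} are in force. The letter $C$ denotes constants depending only on the model.

\begin{prop}\label{mix}
The sequence $a_n$ converges to a limit $A$. There are a measure $\nu$ on infinite futures $(\xi_t)_{t\geq1}$ and a measure $\check\nu$ on infinite pasts $(\xi_t)_{t\leq0}$, both of mass $A$, such that for all $r$ and $\theta$,
\[
\lim_{n\to\infty}\sum_{u,v}\left|W_n^\theta(u,v)-\ind_{\theta=1}A^{-1}\nu(u)\check\nu(v)\right|=0 .
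\]
Here $\nu(u)$ is the mass of the futures beginning with $u$, and $\check\nu(v)$ that of the pasts ending with $v$.
\end{prop}

\subsection{Step 1: the infinite polymer}
Let $\nu_n$ be the restriction of $W$ to length $n$, and $\nu_n(u)$ the weight of the paths beginning with $u$. By (\ref{concat}),
\begin{equation}\label{dom}
\nu_n(u)\leq C_0\nu_m(u)\quad\text{for }|u|\leq m\leq n,\qquad\text{and so}\quad\nu_n(u)\leq C_0W(u).
\end{equation}
Choose a sequence $M\to\infty$ along which $M^{-1}\sum_{|u|\leq n\leq M}\nu_n(u)$ converges for every word $u$. By (\ref{dom}), the convergence holds in $\ell^1$ over the words of each length. The limits define a measure $\nu$ on futures, with mass in $[1,C_0]$ and $\nu(u)\leq C_0W(u)$. Let $\check\nu$ be its image under time reversal.

The proof of (\ref{two}) remains valid if one or both copies of $W$ are replaced by $\check\nu$ and $\nu$. We can therefore approximate $\phi$ by $\phi_r$ and pass to the limit in (\ref{concat}). For every finite path $\omega$ this gives
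\[
\nu(\omega\,d\omega^+)=W(\omega)\phi(\omega,\omega^+)\nu(d\omega^+),\qquad
\check\nu(d\omega^-\,\omega)=\check\nu(d\omega^-)\phi(\omega^-,\omega)W(\omega).
\]
In the same way, $a_{n+m}\geq1$ gives $Z:=\int\phi\,d\check\nu\,d\nu\geq1$. Define the probability $P=Z^{-1}\phi\cdot(\check\nu\otimes\nu)$ on two-sided sequences of steps. Then
\begin{equation}\label{gibbs}
P(d\omega^-\,\omega\,d\omega^+)=Z^{-1}\check\nu(d\omega^-)\,\phi(\omega^-,\omega)W(\omega)\phi(\omega^-\omega,\omega^+)\,\nu(d\omega^+).
\end{equation}
This holds whether time $0$ is placed just before or just after $\omega$, because $\phi(\omega^-,\omega)\phi(\omega^-\omega,\omega^+)=\phi(\omega^-,\omega\omega^+)\phi(\omega,\omega^+)$. Hence $P$ is stationary.

\subsection{Step 2: joining a past to a future}
\begin{lemma}\label{glue}
Let $q\geq1$. For $\check\nu\otimes\nu$-almost every $(\omega^-,\omega^+)$ there are $s,t\geq0$ with the following property. Delete the last $s$ steps of $\omega^-$ and the first $t$ steps of $\omega^+$. For each element of $\Gamma=\Z/q\Z\times(\Z/3\Z)^d$, the two remaining paths can be joined by a path $\pi$ such that:
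\begin{itemize}
\item the length and the displacement of $\pi$ have the prescribed residues;
\item $W(\pi)>0$, and both factors $\phi$ in (\ref{gibbs}) are equal to $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be a finite symmetric generating set of nonzero steps in the support of $\mu$. Distances refer to the word metric of $\mathcal S$. Put $N=|\Gamma|$, and let $\mathcal A^\pm$ be the trace of $\omega^\pm$.

Since $G_z\in\ell^2$, $G_z*G_z$ tends to $0$ at infinity. For fixed $x$, the mass of the event that $\mathcal A^-$ meets $x+y+\mathcal A^+$ is at most $C_0^2\,G_z*G_z(x+y)$, which tends to $0$ as $|y|\to\infty$. So almost surely there is $y$ such that the distance $D$ between $\mathcal A^-$ and $y+\mathcal A^+$ is at least $|\mathcal S|(N+1)^2$.

Take a geodesic of length $D$ between these two sets. Its endpoints determine $s$ and $t$. Some step $\mathbf e$ occurs in it at least $(N+1)^2$ times. Reorder the steps, which gives another geodesic, so that it contains a run of $(N+1)^2$ steps $\mathbf e$. Give the index $i$ to its $i$-th vertex, the index $0$ to all of $\mathcal A^-$, and the index $D$ to all of $y+\mathcal A^+$. Points with indices $i<j$ are at distance at least $j-i$.

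Call $f\in\mathcal S$ allowed if it is not a negative multiple of $\mathbf e$. Insert at most $N$ allowed steps in the run, one after each group of $N+1$ steps, translating everything that follows. This creates no intersection. Indeed, consider two points with indices $i\leq j$ which are separated by an inserted step. If $j-i>N$, they remain distinct, since their difference has changed by at most $N$ steps. If $j-i\leq N$, they lie on the run and their difference is $(j-i)\mathbf e+f\neq0$.

It remains to see that the elements $(1,f)$, $f$ allowed, generate $\Gamma$. Every element of $\Gamma$ is then a sum of at most $N$ of them. Some $f\in\mathcal S$ is not parallel to $\mathbf e$, so the generated subgroup contains $(1,f)+(1,-f)=(2,0)$. For every $f\in\mathcal S$ one of $\pm f$ is allowed, so it contains both $(1,\pm f)$, hence $(0,2f)$, hence $(0,f)$ and $(1,0)$.
\end{proof}

\subsection{Step 3: mixing of the infinite polymer}
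Under $P$, let $\zeta_0$ be uniform on $(\Z/3\Z)^d$ and independent of the steps, and define $\zeta_t$ for $t\in\Z$ by $\zeta_t-\zeta_{t-1}=\xi_t$ modulo $3$. The sequence $Y_t=(\xi_t,\zeta_t)$ is stationary. Let $T$ be the shift.

\begin{lemma}\label{regular}
The joint law of $(Y_t)_{t\leq0}$ and $(Y_t)_{t>n}$ is at total variation distance $o(1)$ from the product of its marginals.
\end{lemma}

\begin{proof}
We first show that $T^q$ is ergodic for every $q$. Let $E$ be $T^q$-invariant. Apply the ergodic theorem, backward and forward, to cylinder approximations of $E$. This gives strictly $T^q$-invariant events $E^-$ and $E^+$, both almost surely equal to $E$, which depend only on the remote past and on the remote future respectively.

Suppose $0<P(E)<1$, and let $Y,Y'$ be independent copies. With positive probability $Y\in E^-$ and $Y'\notin E^+$. Join the past of $Y$ to the future of $Y'$ by lemma \ref{glue}, with a path of length $s+t$ modulo $q$ and displacement $\zeta'_t-\zeta_{-s}$ modulo $3$. The new sequence agrees with $Y$ in the remote past, and with a shift of $Y'$ by a multiple of $q$ in the remote future. So it belongs to $E^-\setminus E^+$. There are countably many triples $(s,t,\pi)$, and for each of them the law of the two retained pieces is absolutely continuous with respect to $\check\nu\otimes\nu$. By (\ref{gibbs}) and stationarity, $P(E^-\setminus E^+)>0$, a contradiction.

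We now use the theorem of Rokhlin and Sinai \cite{RS}: for a stationary sequence on a countable alphabet with finite one-site entropy, the past and future tail $\sigma$-fields coincide up to null sets. It applies since $P(\xi_1=x)\leq C\mu(x)$ and $\mu$ has finite variance. Call this $\sigma$-field $\mathcal T$.

The joint law of $(Y_t)_{t\leq0}$ and $(Y_t)_{t>0}$ is absolutely continuous with respect to a product measure. Hence it has a density $\varrho$ with respect to the product of its marginals. Since $\mathcal T$ is measurable with respect to both sides, it is purely atomic: a non-atomic part would put a fixed mass on sets $\bigcup_iE_i\times E_i$ of arbitrarily small product measure. The shift permutes the atoms and preserves their mass, so each atom is invariant under some $T^q$. Thus $\mathcal T$ is trivial.

The density in the statement is the conditional expectation of $\varrho$, in its second variable, given $(Y_t)_{t>n}$. It tends to $1$ in $L^1$ by reverse martingale convergence.
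\end{proof}

\subsection{Proof of proposition \ref{mix}}
\begin{proof}
Let $H^-=\int\phi(\cdot,\omega^+)\nu(d\omega^+)$ and $H^+=\int\phi(\omega^-,\cdot)\check\nu(d\omega^-)$. Since $\zeta_n-\zeta_0=X_n$ modulo $3$, lemma \ref{regular} and (\ref{gibbs}) give
\[
\sum_{|\omega|=n}\theta(X_n)\phi(\omega^-,\omega)W(\omega)\phi(\omega^-\omega,\omega^+)\longrightarrow\ind_{\theta=1}Z^{-1}H^-(\omega^-)H^+(\omega^+)
\]
in $L^1(\check\nu\otimes\nu)$. Replace $\phi$ by $\phi_R$ everywhere, and call $k^\theta_{n,R}$ and $H_R^\pm$ the resulting functions. They are bounded by $C_0$ and depend on $R$ steps of $\omega^\pm$. By (\ref{two}),
\begin{equation}\label{kernel}
\limsup_{n\to\infty}\nor{k^\theta_{n,R}-\ind_{\theta=1}Z^{-1}H_R^-H_R^+}_{L^1(\check\nu\otimes\nu)}\leq C\tau(R).
\end{equation}

Fix $r$ and $\varepsilon>0$, and take $R\geq r$ with $\tau(R)\leq\varepsilon$. Average (\ref{dom}) over $m$. For some $M\geq2R$ we find that, on words of length $R$, $\nu_M$ is at most $C_0\nu$ plus a measure of mass $\varepsilon$. The same holds for the last $R$ steps and $\check\nu$.

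Now apply lemma \ref{local}, with parameter $R$, to three pieces of lengths $M,n,M$, and use (\ref{kernel}) for the middle one. For all large $n$, the function $W^\theta_{n+2M}(u,v)$ is within $C\varepsilon$, in $\ell^1$, of $\ind_{\theta=1}F(u)F'(v)$, where $F$ and $F'$ do not depend on $n$. As $\varepsilon$ is arbitrary, $W_n^\theta\to0$ for $\theta\neq1$, and $W_n^1$ converges to a product. In particular $a_n$ converges. The marginals of the limit are $\nu$ and $\check\nu$, by the definition of $\nu$.
\end{proof}

\section{Upper bound}
We return to the general setting of section 2.

\begin{prop}\label{upper}
For $b\geq1$ and $0<\delta<d/4$ there are $\eta\in]0,1]$ and $C$, depending only on $d,b,\delta$, with the following property. Suppose that $z\leq z_c$, that $B(z)\leq b$, and that for some integers $r\geq1$ and $g\geq2r$,
\begin{equation}\label{crit}
\tau(r)\leq\eta,\qquad\sum_{u,v}|W_g^\theta(u,v)|\leq\eta\quad\text{for all }\theta\neq1 .
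\end{equation}
Then $\nor{a_n}_2\leq C(n/g)^{-d/4+\delta}$ for all $n\geq1$.
\end{prop}

We say that a nonnegative function on $\Z^d$ is \emph{of type} $(h,\varepsilon)$ if it can be written $f+f'$ with $f,f'\geq0$, $\nor f_2\leq h$ and $\nor{f'}_1\leq\varepsilon$. This property passes to smaller nonnegative functions and to convolutions with a probability.

\subsection{Step 1: a Fourier estimate}
\begin{lemma}\label{fourier}
Let $\rho_1,\dots,\rho_{2\ell}$ be probabilities on $\Z^d$ of type $(h,1/4)$. Suppose that $|\sum_x\theta(x)\rho_i(x)|\leq1/2$ for all $i$ and all $\theta\neq1$. Then $\rho_1*\dots*\rho_{2\ell}$ is of type $(C\ell^{-d/4}h,4^{-\ell})$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Write $\rho_i=f_i+f'_i$, and give the dual torus its Haar probability. Fix $i$, and let $\psi=1-|\hat\rho_i|^2$ and $L_t=\{\psi\leq t\}$. If $\xi,\xi'$ are independent with law $\rho_i$, then $2\psi(k)=E|1-e^{\mathrm{i}k\cdot(\xi-\xi')}|^2$. So $\sqrt\psi$ is even and subadditive.

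Let $t\leq1/8$. If $k,k'\in L_t$, then $\psi(k-k')\leq1/2$. By hypothesis, $\psi\geq3/4$ at the nonzero points of order $3$. Therefore $k\mapsto3k$ is injective on $L_t$. It maps $L_t$ into $L_{9t}$, so $|L_t|\leq3^{-d}|L_{9t}|$. On $L_{1/8}$ we have $|\hat f_i|\geq1/2$, and Parseval's identity gives $|L_{1/8}|\leq4h^2$. Hence $|L_t|\leq Ct^{d/2}h^2$ for $t\leq1/8$. For any $j$ we deduce
\[
\int|\hat f_j|^2|\hat\rho_i|^{2\ell}\leq(7/8)^\ell h^2+\int_{L_{1/8}}e^{-\ell\psi}\leq C\ell^{-d/2}h^2 .
\]
By H\"older's inequality, $\nor{f_j*\rho_{\ell+1}*\dots*\rho_{2\ell}}_2\leq C\ell^{-d/4}h$. Finally,
\[
\rho_1*\dots*\rho_\ell=\sum_{j=1}^\ell f'_1*\dots*f'_{j-1}*f_j*\rho_{j+1}*\dots*\rho_\ell+f'_1*\dots*f'_\ell .
\]
After convolution with $\rho_{\ell+1}*\dots*\rho_{2\ell}$, the $j$-th term has $\ell^2$ norm at most $4^{1-j}C\ell^{-d/4}h$, and the last term has mass at most $4^{-\ell}$.
\end{proof}

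\subsection{Step 2: from one scale to the next}
\begin{lemma}\label{scale}
There is $C_1=C_1(d,b)\geq1$ such that, for every large enough multiple $K$ of $4$, the following holds if $\eta=\eta(d,b,K)$ is small enough. Assume (\ref{crit}). If $m\geq g$ and $a_m$ is of type $(h,K^{-d})$, then $a_{K(g+m)}$ is of type $(C_1K^{-d/4}h,K^{-d})$.
\end{lemma}

\begin{proof}
Cut the path into pieces $\gamma_1,\omega_1,\dots,\gamma_K,\omega_K$ with $|\gamma_i|=g$ and $|\omega_i|=m$. By lemma \ref{local}, $W\leq\widetilde W$, and $\widetilde W$ has mass at most $2C_0$ if $\eta$ is small.

Fix the first $r$ and the last $r$ steps of every $\gamma_i$. Then $\widetilde W$ factorizes, and the endpoint has the measure $p_1*q_1*\dots*p_K*q_K$. Here $p_i$ is the displacement measure, under $W$, of the paths of length $g$ with the prescribed ends. The measure $q_i$ is that of $\omega_i$, including its factors $\phi_r$, so $q_i\leq a_m(\cdot)$.

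Put $c=(4C_0^2)^{-2}$. We discard two kinds of prescriptions.
\begin{itemize}
\item Those with $|\sum_x\theta(x)p_i(x)|>\nor{p_i}_1/2$ for some $i$ and some $\theta\neq1$. By (\ref{crit}), their total mass is at most $2\cdot3^dKC_0^{2K}\eta$.
\item Those with $\nor{q_i}_1<c$ for at least $K/2$ indices. The sum of $\prod_i\nor{p_i}_1$ over all prescriptions is at most $C_0^K$. So their total mass is at most $C_0^{2K}c^{K/2}=4^{-K}$.
\end{itemize}
For any other prescription, at least $K/2$ of the normalized measures $p_i*q_i$ satisfy the hypotheses of lemma \ref{fourier}, with $h/c$ in place of $h$, provided $K^{-d}\leq c/4$. Apply that lemma with $\ell=K/4$ and sum over the prescriptions. We find that $a_{K(g+m)}$ is of type
\[
\left(C_1K^{-d/4}h,\ \ 2C_04^{-K/4}+4^{-K}+2\cdot3^dKC_0^{2K}\eta\right).
\]
The second entry is at most $K^{-d}$ when $K$ is large and then $\eta$ is small.
\end{proof}

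\subsection{Proof of proposition \ref{upper}}
\begin{proof}
Choose $K$ so large that lemma \ref{scale} applies, that $C_1K^{-d/4}\leq(2K)^{-d/4+\delta}$, and that $2C_0K^{-d}\leq K^{-d/4}$. Let $n_0=g$ and $n_{j+1}=K(g+n_j)\leq2Kn_j$. Since $\nor{a_g}_2\leq C_0$, the function $a_{n_j}$ is of type $(h_j,K^{-d})$ with $h_j=C_0(C_1K^{-d/4})^j$.

We now remove the exceptional part. As $n_{j+1}\geq2n_j$, submultiplicativity gives
\[
\nor{a_{n_{j+1}}}_2\leq C_0\nor{a_{n_j}*a_{n_j}}_2\leq C_0^2h_j+C_0K^{-d}\nor{a_{n_j}}_2 .
\]
Since $C_0K^{-d}\leq h_{j+1}/(2h_j)$, the ratio $\nor{a_{n_j}}_2/h_j$ is bounded by a constant depending on $d,b,K$. For $n_j\leq n<n_{j+1}$ we have $\nor{a_n}_2\leq C_0\nor{a_{n_j}}_2$ and $n/g\leq(2K)^{j+1}$, which gives the result. For $n<g$ it follows from lemma \ref{bounded}.
\end{proof}

\section{Proof of theorem \ref{brown}}
Here $z=z_c$, so $1\leq a_n\leq C_0$. The first conclusion is contained in proposition \ref{mix}. That proposition also shows that (\ref{crit}) holds for any $\eta$, if we take first $r$ and then $g$ large. So $\nor{a_n}_2\leq C_\delta n^{-d/4+\delta}$ for every $\delta>0$. By the Cauchy--Schwarz inequality, and since $d/4-1/8\geq9/8$,
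\begin{equation}\label{power}
\max_xa_n(x)\leq n^{-d/2+o(1)},\qquad\tau(r)\leq2\sqrt{B(z_c)}\sum_{s>r}\nor{a_s}_2\leq Cr^{-1/8}.
\end{equation}

\subsection{Step 1: a rate of mixing}
\begin{lemma}\label{rate}
Let $m,m'\geq g$. For paths of length $m+g+m'$, write the marginal of $W$ on the first $m$ and the last $m'$ steps as $\Phi(\omega,\omega')W(\omega)W(\omega')$. Then $\Phi\leq C_0$, and there are functions $0\leq F,F'\leq C$, invariant under changing the sign of all the steps, such that
\[
\sum_{\omega,\omega'}\left|\Phi(\omega,\omega')-F(\omega)F'(\omega')\right|W(\omega)W(\omega')\leq Cg^{-1/16}.
\]
\end{lemma}

\begin{proof}
On pairs of words of length $r$, let $\Pi_r(u,v)=A^{-1}\nu(u)\check\nu(v)$ and $e(n,r)=\nor{W_n^1-\Pi_r}_1$. Define the product
\[
(U\circ U')(u,v)=\sum_{v',u'}U(u,v')\phi_r(v',u')U'(u',v),
\]
which satisfies $\nor{U\circ U'}_1\leq\nor U_1\nor{U'}_1$. By (\ref{two}), $W^1_n\circ W^1_{n'}$ is within $C\tau(r)$ of $W^1_{n+n'}$. Letting $n$, $n'$ or both tend to infinity, we see that $\Pi_r\circ W^1_{n'}$, $W^1_n\circ\Pi_r$ and $\Pi_r\circ\Pi_r$ are within $C\tau(r)$ of $\Pi_r$. Therefore
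\begin{equation}\label{contract}
e(n+n',r)\leq e(n,r)e(n',r)+C\tau(r)\qquad(n,n'\geq2r).
\end{equation}

To start this recursion, let $r\geq r_0$ and apply lemma \ref{local}, with parameter $r_0$, to the lengths $r,n,r$. The function $W^1_{2r+n}$ is within $C\tau(r_0)+Ce(n,r_0)$ of a function which does not depend on $n$. Letting $n\to\infty$, $\Pi_r$ is within $C\tau(r_0)$ of the same function. So there are $r_0$ and $n_0$ such that $e(n,r)\leq1/2$ for all $r\geq r_0$ and $n\geq2r+n_0$.

For large $r$, any $n\geq r^2$ is a sum of at least $r/4$ such lengths. Then (\ref{contract}) and (\ref{power}) give $e(n,r)\leq2^{-r/4}+C\tau(r)\leq Cr^{-1/8}$.

We may assume that $g$ is large. Take $r=\lfloor\sqrt g\rfloor$, apply lemma \ref{local} to the lengths $m,g,m'$, and replace $W_g^1$ by $\Pi_r$. This gives the statement with $F=A^{-1}H_r^-$ and $F'=H_r^+$.
\end{proof}

\subsection{Step 2: the covariance}
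Let $f:\Z^d\to\R$ be odd, with $\nor f_\mu^2=\sum_xf(x)^2\mu(x)<\infty$. For an interval $I$ put $S_I=\sum_{t\in I}f(\xi_t)$. This variable is centered under $\PP_n$. Let $V(m)$ be the supremum of $\EE_nS_I^2$ over all $n$ and all $I\subset[1,n]$ with $|I|\leq m$. By (\ref{concat}), $V(1)\leq C\nor f_\mu^2$.

Let $I,I'$ be adjacent intervals with at most $m$ elements, and let $g=\lceil m^{1/4}\rceil$. Remove the last $g$ steps of $I$ and use them as the gap in lemma \ref{rate}. The product $FF'$ contributes nothing to the covariance, by symmetry. The difference $\Phi-FF'$ is bounded, so its $L^2(W\otimes W)$ norm is at most $Cg^{-1/32}$. Hence
\[
|\EE_nS_IS_{I'}|\leq Cg^{-1/32}V(m)+Cg\nor f_\mu\sqrt{V(m)}\leq Cm^{-\kappa}\left(V(m)+m\nor f_\mu^2\right),
\]
with $\kappa=1/128$. If $|I|<2g$ or $|I'|<g$, this follows directly from the Cauchy--Schwarz inequality. Thus $V(2m)\leq2V(m)+Cm^{-\kappa}(V(m)+m\nor f_\mu^2)$, and iteration gives
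\begin{equation}\label{var}
V(m)\leq Cm\nor f_\mu^2,\qquad|\EE_nS_IS_{I'}|\leq Cm^{1-\kappa}\nor f_\mu^2 .
\end{equation}

By proposition \ref{mix} and (\ref{two}), the law under $\PP_n$ of $m$ consecutive steps tends to their law under $P$ when their distance to both ends tends to infinity. These laws are dominated by $CW$, so second moments converge too, and (\ref{var}) holds under $P$. Consequently there is $\sigma^2(f)$ such that
\begin{equation}\label{sigma}
\left|m^{-1}E_PS_{[1,m]}^2-\sigma^2(f)\right|\leq Cm^{-\kappa}\nor f_\mu^2\qquad(m=2^j).
\end{equation}
Cut a long interval $I$ into blocks of length $m=2^j$ and one shorter block, and merge neighbouring blocks in pairs repeatedly. By (\ref{var}), $\EE_nS_I^2$ differs from the sum of the variances of the blocks by at most $C|I|m^{-\kappa}\nor f_\mu^2$. So $\EE_nS_I^2/|I|\to\sigma^2(f)$ as $|I|\to\infty$, uniformly in $n$ and in the position of $I$. In particular $\sigma^2$ is a quadratic form bounded by $C\nor f_\mu^2$.

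Define $\Sigma$ by $y^\top\Sigma y=\sigma^2(x\mapsto y\cdot x)$. Then $\frac1n\EE_n[X_nX_n^\top]\to\Sigma$. With Chebyshev's inequality and (\ref{power}), this also gives $\max_x\PP_n(X_n=x)=n^{-d/2+o(1)}$.

Suppose that $y^\top\Sigma y=0$ for a unit vector $y$. By (\ref{var}) and (\ref{sigma}), for $m=2^j$ we have $|X_m|\leq Cm^{1/2}$ and $|y\cdot X_m|\leq Cm^{(1-\kappa)/2}$ with $P$-probability at least $1/2$. This region contains at most $Cm^{(d-\kappa)/2}$ lattice points. But $P(X_m=x)\leq Ca_m(x)\leq m^{-d/2+o(1)}$, a contradiction. So $\Sigma$ is positive definite.

\subsection{Step 3: the invariance principle}
Suppose first that $f$ is bounded, and define $V_3(m)$ like $V(m)$ with $|S_I|^3$ in place of $S_I^2$. Expand $(|S_I|+|S_{I'}|)^3$ and bound the mixed terms by dropping $\phi$ at the junction. This gives $V_3(2m)\leq2V_3(m)+CV(m)^{3/2}$, hence $V_3(m)\leq C_fm^{3/2}$.

Let $0=t_0<\dots<t_k=1$, let $f_1,\dots,f_k$ be bounded and odd, and consider
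\[
\frac1{\sqrt n}\sum_{i=1}^k\ \sum_{nt_{i-1}<t\leq nt_i}f_i(\xi_t).
\]
Cut each of the $k$ intervals into $K$ blocks of equal length, with gaps of about $n^{1/4}$ steps between all blocks. The gaps are negligible by (\ref{var}). For fixed $K$, lemma \ref{rate} shows that the blocks are asymptotically independent in total variation. Their normalized sums are centered, their variances add up in the limit to $\sum_i(t_i-t_{i-1})\sigma^2(f_i)$, and their third absolute moments add up to $O(K^{-1/2})$. Letting $n$ and then $K$ tend to infinity, Lyapunov's theorem gives a Gaussian limit with this variance.

By (\ref{var}), truncation extends this to $f_i(x)=y_i\cdot x$. So the finite-dimensional distributions converge. Finally, (\ref{concat}) and (\ref{var}) give
\[
\EE_n\left[|X_t-X_s|^2|X_{t'}-X_t|^2\right]\leq C(t'-s)^2\qquad(s\leq t\leq t'\leq n).
\]
Convergence in the Skorokhod space follows from this moment bound by \cite[Theorem 13.5]{Bill}. \qed

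\section{Proof of proposition \ref{long} and theorems \ref{stab} and \ref{generic}}

\begin{proof}[Proof of proposition \ref{long}]
\emph{Paths of bounded diameter.} Let $\Theta_R(z)$ be the total weight $\sum z^{|\omega|}w(\omega)$ of the paths of diameter at most $R$. Join any number of such paths by steps whose first coordinate exceeds $2R$. Their traces are disjoint, and the decomposition can be recovered from the result. The total weight is finite for $z<z_c$, so $\Theta_R(z)\,z\,\mu(x_1>2R)\leq1$. Since $z_c\geq1$,
\begin{equation}\label{diam}
\Theta_R(z_c)\leq CR^\alpha\qquad(R\geq1).
\end{equation}

\emph{Paths with bounded steps.} Let $\chi_s(z)$ be the total weight of the paths whose steps all have size at most $s$. We claim that there is $L$ such that
\begin{equation}\label{steps}
\chi_s(z_c)\leq Ls^\alpha\quad\text{for all large }s .
\end{equation}
If this fails for some large $s$, there is $z<z_c$ with $\chi_s(z)=Ls^\alpha$, and $z>1/2$ because $\chi_s(1/2)\leq2$. Let $J_s$ be the restriction of $\mu$ to $\{s<|x|\leq2s\}$. Assumption 2 gives $\nor{J_s}_1\geq cs^{-\alpha}$ and $\nor{J_s}_\infty\leq Cs^{-d}\nor{J_s}_1$.

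Sample $k=\lceil\log s\rceil$ independent paths according to the normalized weights in $\chi_s(z)$. Join them by independent steps of law $J_s/\nor{J_s}_1$. By submultiplicativity, each path has on average at most $\chi_s(z)$ vertices. Two given vertices of different paths coincide with probability at most $Cs^{-d}$, as one sees by integrating over one of the joining steps. So the expected number of such coincidences is at most $Ck^2L^2s^{2\alpha-d}$, which tends to $0$. The expected diameter is at most $2kLs^{\alpha+1}$.

Thus, for large $s$, with probability at least $1/2$ the $k$ traces are disjoint and the diameter is at most $s^{\alpha+2}$. The decomposition can again be recovered, so (\ref{diam}) gives
\[
\tfrac12(Ls^\alpha)^k\left(z\nor{J_s}_1\right)^{k-1}\leq Cs^{\alpha(\alpha+2)}.
\]
The left side is at least $\frac12(cL/2)^{k-1}$. If $L$ is a large enough constant, this is impossible for large $s$, and (\ref{steps}) follows.

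\emph{The bubble.} Consider the paths whose largest step has size in $]s,2s]$, and cut them at such a step. By Young's inequality and (\ref{steps}), their contribution to $G_{z_c}$ has $\ell^2$ norm at most
\[
z_c\,\chi_{2s}(z_c)^2\nor{J_s}_2\leq Cs^{2\alpha}s^{-\alpha-d/2}=Cs^{\alpha-d/2}.
\]
This is summable over large dyadic $s$. The remaining paths have bounded steps, and so finite total weight by (\ref{steps}).
\end{proof}

\begin{proof}[Proof of theorem \ref{stab}]
Let $z_c$ and $B_0=B(z_c)$ refer to $(\mu,\beta)$. Take $\eta$ from proposition \ref{upper} with $b=B_0+1$ and $\delta=1/8$. Using proposition \ref{mix}, choose $r$ and $g\geq2r$ such that, for $(\mu,\beta)$ at $z_c$,
\[
\tau(r)<\eta/2,\qquad\sum_{u,v}|W_g^\theta(u,v)|<\eta\quad(\theta\neq1).
\]
Suppose that $(\mu_i,\beta_i)\to(\mu,\beta)$ and that all these models have an infinite critical bubble. Their bubble $B_i$ is continuous below the critical point. So there is a subcritical $z_i$ with $B_i(z_i)=B_0+\eta/2$. Let $a_n^{(i)}$ be the corresponding weights. By lemma \ref{bounded}, $a_n^{(i)}\leq C_0$ for all $n$ and $i$. Taking $n=1$ shows that $z_i$ is bounded, and we may assume that $z_i\to z_*$. For each fixed length, the weights of the paths then converge in $\ell^1$. Hence $c_nz_*^n\leq C_0$ for all $n$, and $z_*\leq z_c$.

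If $z_*<z_c$, then $c_nz_*^n<1$ for some $n$. By submultiplicativity, $a_n^{(i)}$ decays exponentially in $n$, uniformly in large $i$.

If $z_*=z_c$, then by (\ref{tau}) the tail of the $i$-th bubble beyond $r$ tends to $\eta/2+\tau(r)<\eta$. So (\ref{crit}) holds for large $i$, with the same $r$ and $g$. Proposition \ref{upper} gives $\|a_n^{(i)}\|_2\leq C(n/g)^{-9/8}$, uniformly in large $i$.

In both cases dominated convergence gives $B_i(z_i)\to B(z_*)\leq B_0$. This contradicts the choice of $z_i$.
\end{proof}

\begin{proof}[Proof of theorem \ref{generic}]
In the first case assumption 1 holds, and we apply proposition \ref{long} and theorem \ref{brown}.

For the second, let $\mathcal O$ be the set of the $\mu\in\mathcal M_p$ whose support generates $\Z^d$ and which satisf y the bubble condition for all $\beta\in[\beta_0,\infty]$. Generating $\Z^d$ is an open condition. So $\mathcal O$ is open, by theorem \ref{stab} and the compactness of $[\beta_0,\infty]$. To see that it is dense, take $\alpha\in]p,d/2[$ and let $\mu_\alpha(x)$ be proportional to $|x|^{-d-\alpha}\ind_{x\neq0}$. If $\mu$ is symmetric with finite support, then $(1-\varepsilon)\mu+\varepsilon\mu_\alpha$ satisfies assumption 2. It belongs to $\mathcal O$ by proposition \ref{long}, and tends to $\mu$ in $\mathcal M_p$ as $\varepsilon\to0$. Such laws $\mu$ are dense. Theorem \ref{brown} applies on $\mathcal O$.

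For the third, Hara and Slade \cite{HS1,HS2} proved that the nearest-neighbour self-avoiding walk satisfies the bubble condition for $d\geq5$. We conclude by theorems \ref{stab} and \ref{brown}.
\end{proof}

\end{document}
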